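\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\sV}{\mathsf V}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{Main}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Question}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\title[Volume-preserving diffeomorphism groups in H\"older classes]{Exact volume-preserving diffeomorphism groups\\ of class $C^{k+\alpha}$ are simple}
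\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Thurston and Banyaga, the smooth volume-preserving (resp., symplectic) diffeomorphisms of a closed manifold that are isotopic to the identity with zero flux form a simple group.
We extend these theorems to finite differentiability.
For volume forms, we prove simplicity in every dimension and every class $C^{k+\alpha}$ with $k\geq1$ and $0<\alpha<1$.
For symplectic forms in dimension $n$, we require $k\geq n-1$.
In particular, the $C^{1+\alpha}$ diffeomorphisms of the 2-sphere preserving an area form constitute a simple group.
The proof resembles the swindle used for telescoping manifolds, but takes place in frequency space.
\end{abstract}

\maketitle

\section{Introduction}

The classical transformation groups of a closed connected $n$-manifold tend to be simple once their evident quotients are removed.
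We list the instances closest to our subject.
Thurston \cite{Thurston} proved that the identity component of the group of $C^\infty$ diffeomorphisms is simple, and Mather \cite{Mather} proved this in class $C^r$ for $r\neq n+1$.
For $C^\infty$ diffeomorphisms preserving a volume form or a symplectic form, the kernel of the flux homomorphism is simple, by work of Thurston and of Banyaga, respectively \cite{Banyaga,BanyagaBook}.
At the other end of the scale, Fathi \cite{Fathi} proved the analogous statement for measure-preserving homeomorphisms when $n\geq3$, whereas it fails on surfaces, by work of Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini, and Smith \cite{CHS,CHMSS}.

This leaves the problem of whether the theorems of Thurston and Banyaga hold in class $C^r$ with $1\leq r<\infty$.
To our knowledge, it has not been decided for any such $r$ on any manifold.
Neither classical method applies: the smooth proofs rest on a KAM theorem of Herman, which loses derivatives, and Mather's proof conjugates by homotheties, which change volume.
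We solve the problem for volume forms and all non-integer $r$, and for symplectic forms and all large non-integer $r$.
Our argument does not cover integer $r$.

After stating the results, we outline the method and record some applications and questions.

\medskip
\noindent\textbf{Notation.}
Throughout, $M$ is a closed connected smooth manifold of dimension $n\geq2$, and $\omega$ is a smooth volume form or a smooth symplectic form on $M$, of degree $p$.
A map preserving $\omega$ is \emph{conservative}.
If $r=k+\alpha$ with $k\in\Z$ and $0<\alpha<1$, then $C^r$ is the class of maps with $\alpha$-H\"older derivatives of order $k$.
For $1\leq r\leq\infty$:
\begin{itemize}
\item $\cD^r$ is the group of all conservative $C^r$ diffeomorphisms of $M$.
\item An \emph{isotopy} is a path in $\cD^r$ that starts at the identity and is continuous in the $C^1$ topology (smooth, if $r=\infty$). The endpoints of isotopies form the group $\cD^r_0$.
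\item The \emph{flux} of an isotopy is the class in $H^{p-1}(M;\R)$ whose value on a cycle is the integral of $\omega$ over the track of the cycle. The endpoints of isotopies with zero flux are called \emph{exact}, and they form the group $\cH^r$.
\end{itemize}
For a symplectic form, $\cH^\infty$ is the group of Hamiltonian diffeomorphisms.

\begin{Main}\label{thm:volume}
If $\omega$ is a volume form and $r>1$ is not an integer, then $\cH^r$ is simple.
\end{Main}

\begin{Main}\label{thm:symplectic}
If $\omega$ is a symplectic form and $r>n-1$ is not an integer, then $\cH^r$ is simple.
\end{Main}

The two statements agree on surfaces.
We prove them together, using the following terminology.

\begin{Def}[Admissible regularity]
Let $r_0=1$ if $\omega$ is a volume form, and let $r_0=n-1$ if $\omega$ is symplectic.
A real number $r$ is \emph{admissible} if $r>r_0$ and $r\notin\Z$.
\end{Def}

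Both theorems are deduced from the smooth case together with the next result, which is local and uniform.
Note that the conjugating elements have the same regularity as the element being factored.

\begin{Main}\label{thm:local}
Let $r$ be admissible.
There exist $b_1,\dots,b_m\in\cH^\infty$ and a $C^r$ neighborhood of the identity in $\cD^r$ each element of which has the form $cF$, where $F\in\cD^\infty$ and $c$ is a product of $2m$ conjugates in $\cD^r$ of the elements $b_l^{\pm1}$.
\end{Main}

It follows that lowering the regularity creates no new quotients.

\begin{Cor}\label{cor:quotient}
Let $r$ be admissible.
\begin{enumerate}[(1)]
\item Every nontrivial normal subgroup of $\cD^r$ contains $\cH^r$.
\item The inclusion induces an isomorphism $\cD^\infty/\cH^\infty\to\cD^r/\cH^r$.
\item $\cH^r=[\cH^r,\cH^r]=[\cD^r_0,\cD^r_0]$.
\end{enumerate}
\end{Cor}

\subsection*{Method}
Our argument resembles Vlamis's proof \cite{Vlamis} of uniform perfectness for homeomorphism groups of telescoping 2-manifolds, which builds on work of Anderson \cite{Anderson} and Le Roux--Mann \cite{LeRouxMann}.
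There, a neighborhood of an end is an infinite chain of tubes.
A homeomorphism is first fragmented into pieces, each of which is pushed along the chain by a suitable dilation at infinity $\sigma$.
For such a piece $h$, the infinite product $\vp=\prod_{j\geq0}\sigma^jh\sigma^{-j}$ solves the equation
\begin{equation}\label{eq:swindle}
\vp=h\circ\sigma\vp\sigma^{-1},
\end{equation}
and so $h$ belongs to the normal closure of $\sigma$.

A conservative map of a closed manifold has no wandering open set, so there is no such telescope in $M$.
There is one in frequency space, whose tubes are the dyadic shells $\{2^{j-1}\leq|\xi|\leq2^{j+1}\}$.
No linear map of determinant one shifts all of these tubes in one direction, but a hyperbolic map does so inside a thin cone.
We therefore fragment a diffeomorphism according to the directions of its frequencies and conjugate each piece by its own map.
Admissibility is the condition under which the resulting gain in the $C^r$ norm outweighs the number of pieces.
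We then solve the analogue of \eqref{eq:swindle}.

Several ingredients are borrowed.
The plan of constructing a norm-reducing operator and applying the Schauder fixed point theorem is Mather's \cite{Mather}.
Combining dyadic decompositions with cones in frequency space is standard in the study of transfer operators; see Baladi--Tsujii \cite{BaladiTsujii}, and see DeWitt--Dolgopyat \cite{DeWittDolgopyat} for related Sobolev estimates for random conservative maps.
The chart in Section~\ref{sec:prelim} is of the kind used by Ebin--Marsden \cite{EbinMarsden}, and the final passage to simplicity is the usual double commutator argument \cite{Epstein}.
Our contribution is a norm-reducing operator built from conservative conjugations alone (Propositions~\ref{prop:linear} and~\ref{prop:reduction}).

\subsection*{Applications and questions}
For a volume form on $\mathbb S^2$ or $\mathbb S^3$, the group $\cD^\infty$ is connected, by theorems of Smale \cite{Smale}, Cerf \cite{Cerf}, and Moser \cite{Moser}, and the flux takes values in the zero group.
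Theorem~\ref{thm:volume} and Corollary~\ref{cor:quotient}(2) then give the following.

\begin{Cor}
If $r>1$ is not an integer, then the group of all $C^r$ diffeomorphisms of $\mathbb S^2$ (resp., $\mathbb S^3$) preserving the standard volume form is simple.
In particular, each of its elements is a product of conjugates of a fixed rotation of order two. \qed
\end{Cor}

In integer regularity, we obtain perfectness with an arbitrarily small loss.

\begin{Cor}
If $k>r_0$ is an integer and $0<\delta<1$, then every element of $\cH^k$ is a product of commutators of elements of $\cH^{k-\delta}$. \qed
\end{Cor}

The loss occurs because Fourier multipliers that cut out cones are unbounded on $C^k$.

\begin{Question}
Is $\cH^k$ simple when $k$ is a positive integer?
\end{Question}

The case $k=1$ on a surface is of special interest.
Edtmair \cite{Edtmair} has connected perfectness to symplectic packing stability, and has shown that packing stability fails for a domain in $\R^4$ whose boundary has regularity just below $C^2$.
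Since $C^2$ Hamiltonians generate $C^1$ maps, this matches our threshold $r_0=1$.
In higher dimensions, we do not know whether the threshold in Theorem~\ref{thm:symplectic} reflects anything beyond the method.

\begin{Question}
If $\omega$ is symplectic and $n\geq4$, is $\cH^r$ simple for non-integer $r$ with $1<r<n-1$?
\end{Question}

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notions}
Fix a smooth embedding $M\subset\R^D$ and give $M$ the induced metric.
Self-maps of $M$ and vector fields on $M$ are regarded as $\R^D$-valued functions, so they can be added.
Juxtaposition of maps denotes composition.

Let $s=k+\alpha$ with $0<\alpha<1$.
For a function $u$ on $\R^n$, let $\|u\|_k$ be the largest supremum norm of a derivative of order at most $k$, let $[u]_s$ be the largest $\alpha$-H\"older seminorm of a derivative of order $k$, and let $\|u\|_s=\max\{\|u\|_k,[u]_s\}$.
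On $M$, we take the maximum of these norms over a fixed finite family of coordinate balls.
We use the following standard facts, in which $s>0$ is not an integer; for the first three, see \cite[Appendix~A]{Hormander}.

\begin{enumerate}[(H1)]
\item A closed ball of $C^s(M)$ is compact in the $C^0$ topology, and on it the $C^0$ and $C^{s'}$ topologies agree for all $s'<s$.

\item Let $s>1$. The $C^s$ diffeomorphisms form a group, and right composition with any one of them is a bounded operator on $C^s$.
There is a constant $C$ such that every $\vp\colon M\to M$ with $\|\vp-\id\|_s$ sufficiently small is a diffeomorphism satisfying
\[
\|\vp^{-1}-\id\|_s\leq C\|\vp-\id\|_s\quad\text{and}\quad\|u\circ\vp\|_s\leq C\|u\|_s .
\]

\item Let $Q$ be a smooth fiber-preserving map of vector bundles over $M$, defined near the zero section and vanishing to second order along it.
For $C^0$-small sections $v$ and $w$,
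\[
\|Q(v)-Q(w)\|_s\leq C(\|v\|_0+\|w\|_0)\|v-w\|_s+C(\|v\|_s+\|w\|_s)\|v-w\|_0 .
\]

\item If no point lies in the supports of more than $q$ of the functions $u_1,\dots,u_m$, then $\|\sum u_l\|_s\leq2q\max\|u_l\|_s$.

\item Let $\cG$ be the Green operator of the Hodge Laplacian.
Then $d^*\cG$ is bounded from $C^s$ to $C^{s+1}$ and from $C^0$ to $C^0$.
A closed form $\beta$ is the sum of $dd^*\cG\beta$ and a harmonic form, and the latter vanishes if $\beta$ is exact.
\end{enumerate}

On $\R^n$, we write $\chi(D)$ for the Fourier multiplier with symbol $\chi$.
It is convolution with the inverse Fourier transform $\check\chi$, and $\|\check\chi\|_{L^1}$ is unchanged when $\chi$ is precomposed with an invertible linear map.
We need both halves of the Littlewood--Paley description of H\"older spaces (see \cite[Chapter~VI]{Stein}), again for non-integer $s=k+\alpha>0$.

\begin{enumerate}[(L1)]
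\item If $\chi\in C_c^\infty(\R^n\smallsetminus\{0\})$, then $\|\chi(2^{-j}D)u\|_0\leq C_{\chi,s}2^{-js}\|u\|_s$ for all $j\geq0$.
\item Suppose that, for each $j\geq0$, we have $\|u_j\|_0\leq2^{-js}$ and the Fourier transform of $u_j$ is supported in $\{|\xi|\leq\lambda2^j\}$.
Then $\sum u_j\in C^s$ and $[\sum u_j]_s\leq C\lambda^s$, where $C$ depends only on $n$ and $s$.
\end{enumerate}

The dependence on $\lambda$ in (L2) matters to us, so we recall its proof.
By Bernstein's inequality, the derivatives of $u_j$ of order $l$ are bounded by $C_l(\lambda2^j)^l2^{-js}$.
Hence, the values at $x$ and $y$ of a derivative of order $k$ of the sum differ by at most
\[
C\lambda^k\sum_j2^{-j\alpha}\min\{1,\lambda2^j|x-y|\}\leq C'\lambda^s|x-y|^\alpha .
\]

\subsection{Conservative diffeomorphisms}
The flux of an isotopy is computed after deforming it, relative to its endpoints, to a $C^1$ homotopy.
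By Stokes' theorem, it depends only on the homotopy class of the isotopy relative to its endpoints in the space of continuous self-maps of $M$.
It is additive under composition of isotopies and natural under conjugation.
Thus $\cH^r$ is a normal subgroup of $\cD^r$ containing $[\cD_0^r,\cD_0^r]$.
We use the smooth theory in the following form.

\begin{Thm}[{Thurston, Banyaga; see \cite{Banyaga} and \cite[Chapters~4 and~5]{BanyagaBook}}]\label{thm:smooth}
For a volume form or a symplectic form on a closed connected manifold of dimension at least two, the group $\cH^\infty$ is simple.
\end{Thm}

The map $X\mapsto\iota_X\omega$ identifies vector fields with $(p-1)$-forms.
We call $X$ \emph{closed} (resp., \emph{exact}) if $\iota_X\omega$ is.
The flow of a smooth closed field lies in $\cD^\infty$, and an isotopy generated by smooth exact fields lies in $\cH^\infty$.
Let $\cZ^r$ be the space of closed $C^r$ vector fields, and set
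\[
\cZ^r(\ve)=\{X\in\cZ^r:\|X\|_r\leq\ve\},\qquad \cU^r(\ve)=\{f\in\cD^r:\|f-\id\|_r\leq\ve\}.
\]
The remainder of the section shows that the first of these sets is a local model for the second, and compares $\cD^r$ with $\cD^\infty$.

For a small vector field $u$, let $e_u(x)=\exp_xu(x)$.
Every $C^r$ map near the identity is of this form, the norms $\|u\|_r$ and $\|e_u-\id\|_r$ are comparable when they are small, and $\|e_u-\id-u\|_r\leq C\|u\|_r^2$ by (H3).
Write
\[
e_u^*\omega-\omega=d\iota_u\omega+P(u).
\]
Then $P(u)$ is a smooth function of the 1-jet of $u$ that vanishes to second order at the zero jet.
It is an exact form, because $e_u$ is homotopic to the identity.
Given a $p$-form $\beta$, define the vector field $\cB\beta$ by $\iota_{\cB\beta}\omega=d^*\cG\beta$, and let $\Theta(u)=u+\cB P(u)$.
By (H5),
\begin{equation}\label{eq:theta}
d\iota_{\Theta(u)}\omega=e_u^*\omega-\omega .
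\end{equation}
In particular, $e_u$ is conservative if and only if $\Theta(u)$ is closed.

\begin{Lem}\label{lem:theta}
Let $1<s\leq r$ be non-integers.
There exist $R,C>0$ such that the following holds for each of the norms $|u|=\|u\|_s+\lambda\|u\|_r$ with $0\leq\lambda\leq1$, where for $\lambda=0$ we work in $C^s$.
On the ball $\{|u|\leq R\}$, each $e_u$ is a diffeomorphism, $\Theta$ is injective, and $|\Theta(u)-u|\leq C|u|^2\leq|u|/2$.
Moreover, $\Theta^{-1}$ is defined and $2$-Lipschitz on $\{|X|\leq R/2\}$.
\end{Lem}

\begin{proof}
By (H3) and (H5), for $\sigma\in\{s,r\}$ and $C^1$-small $u$ and $v$,
\[
\|\cB P(u)-\cB P(v)\|_\sigma\leq C(\|u\|_1+\|v\|_1)\|u-v\|_\sigma+C(\|u\|_\sigma+\|v\|_\sigma)\|u-v\|_1 .
\]
Therefore, $|\cB P(u)-\cB P(v)|\leq2C(|u|+|v|)|u-v|$, with $C$ independent of $\lambda$.
For small $R$, the map $\cB P$ is $\frac12$-Lipschitz on the ball of radius $R$, and the contraction principle applies.
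\end{proof}

\begin{Cor}\label{cor:chart}
Let $r>1$ be a non-integer.
There exist $\ve_0,\ve_0',C>0$ and maps $E\colon\cZ^r(\ve_0)\to\cD^r$ and $L\colon\cU^r(\ve_0')\to\cZ^r(\ve_0)$, continuous for the $C^0$ topologies, such that
\[
E(L(f))=f,\qquad\|L(f)\|_r\leq C\|f-\id\|_r,\qquad\|E(X)-\id-X\|_r\leq C\|X\|_r^2 .
\]
\end{Cor}

\begin{proof}
Apply Lemma~\ref{lem:theta} with $s=r$ and $\lambda=0$, and set $E(X)=e_{\Theta^{-1}(X)}$ and $L(e_u)=\Theta(u)$.
In view of \eqref{eq:theta}, only continuity remains to be checked.
The map $\Theta$ is continuous in $C^{s}$ for non-integer $s\in(1,r)$, so by (H1) it is $C^0$-continuous on $\{\|u\|_r\leq R\}$.
This ball is $C^0$-compact and $\Theta$ is injective on it, so $\Theta^{-1}$ is $C^0$-continuous as well.
\end{proof}

The next lemma is essentially due to Zehnder \cite{Zehnder}; we include a proof of the version we need.

\begin{Lem}\label{lem:approx}
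Let $r>1$ be a non-integer, let $1<s<\min\{r,2\}$, and let $f\in\cD^r$.
There exist $g\in\cD^\infty$ with $\|gf^{-1}-\id\|_s$ arbitrarily small.
\end{Lem}

\begin{proof}
By mollifying $f$, choose smooth diffeomorphisms $g_j$ converging to $f$ in $C^s$.
By (H2), both $g_jf^{-1}$ and $fg_j^{-1}$ converge to the identity in $C^s$.
Hence, the forms
\[
\beta_j=(g_j^{-1})^*\omega-\omega=(fg_j^{-1})^*\omega-\omega
\]
are smooth and exact, and they tend to zero in $C^{s-1}$.
For large $j$, Lemma~\ref{lem:theta} provides $u_j=\Theta^{-1}(\cB\beta_j)$, and $u_j\to0$ in $C^s$.
By \eqref{eq:theta} and the identity $u_j=\cB(\beta_j-P(u_j))$, the field $u_j$ solves the first-order system
\[
e_u^*\omega=\omega+\beta_j,\qquad d^*\iota_u\omega=0 .
\]
The linearization of this system at $u=0$ is $(d,d^*)$ applied to $\iota_u\omega$, which has injective symbol.
The same is then true at $u_j$ for large $j$.
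As $s>1$, elliptic regularity for nonlinear systems with injective symbol (see \cite[Appendix]{Besse}) shows that $u_j$ is smooth.
Now $e_{u_j}g_j\in\cD^\infty$, and $e_{u_j}g_jf^{-1}\to\id$ in $C^s$ by (H2).
\end{proof}

Smooth maps are not dense in the $C^r$ norm, so the first part of the following proposition requires an argument.

\begin{Prop}\label{prop:generation}
Let $r>1$ be a non-integer.
\begin{enumerate}[(1)]
\item For every $\ve>0$, the set $\cD^\infty\cup\cU^r(\ve)$ generates $\cD^r$.
\item $\cH^r\cap\cD^\infty=\cH^\infty$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Let $\Gamma$ be the subgroup generated.
Fix $s$ as in Lemma~\ref{lem:approx} and $R$ as in Lemma~\ref{lem:theta}.
By Lemma~\ref{lem:approx}, it suffices to show that $\Gamma$ contains every $e_u\in\cD^r$ with $\|u\|_s<R/3$.
Choose $\lambda>0$ so small that $|u|\leq R/3$.
Then $|\Theta(u)|\leq R/2$, so $u_\tau=\Theta^{-1}(\tau\Theta(u))$ is a $C^r$-continuous path from $0$ to $u$, and $f_\tau=e_{u_\tau}$ lies in $\cD^r$ by \eqref{eq:theta}.
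For fixed $\tau\in[0,1]$, the difference $f_{\tau'}f_\tau^{-1}-\id=(f_{\tau'}-f_\tau)\circ f_\tau^{-1}$ tends to zero in $C^r$ as $\tau'\to\tau$.
The coset $\Gamma f_\tau$ is therefore locally constant in $\tau$, and $e_u=f_1\in\Gamma$.

(2) We first observe that if $e_u\in\cD^\infty$ is $C^1$-close to the identity, then it is the endpoint of a smooth isotopy that stays $C^0$-close to the identity.
Indeed, the exact forms $\beta_\tau=e_{\tau u}^*\omega-\omega$ are $C^0$-small, and so are their primitives $d^*\cG\beta_\tau$.
Moser's method \cite{Moser}, applied with these primitives, yields a smooth family of $C^0$-small diffeomorphisms $\psi_\tau$ such that $e_{\tau u}\psi_\tau\in\cD^\infty$ and $\psi_0=\psi_1=\id$.

Now take an isotopy in $\cD^r$ with zero flux and smooth endpoint.
Subdivide it finely, use Lemma~\ref{lem:approx} to replace the interior vertices by $C^1$-close elements of $\cD^\infty$, and join consecutive vertices using the observation.
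After reparametrization, we have a smooth isotopy with the same endpoint.
It is $C^0$-close to the original, so it also has zero flux.
This proves one inclusion, and the other is clear.
\end{proof}

\section{The telescope of frequencies}\label{sec:frequency}

For the rest of the article, $r=k+\alpha$ is admissible.

\subsection{An example}
Consider the divergence-free field $X=u(x_1)\,\partial/\partial x_n$ on $\R^n$ and, for large $A$, the volume-preserving map $a=\operatorname{diag}(A,\dots,A,A^{1-n})$.
Pushing $X$ forward by $a$ divides its frequencies by $A$ and its amplitude by $A^{n-1}$, and so $[a_*X]_r=A^{1-n-r}[X]_r$.
The map $a$ has the same effect, up to a bounded factor, on all frequencies within an angle $A^{-n}$ of the hyperplane $\{\xi_n=0\}$.
About $A^n$ such wedges cover frequency space.
If we treat each wedge with its own map and add the results, we can expect to have multiplied the norm by roughly $A^{1-r}$.
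This suggests the aim of the section:
\begin{quote}
\emph{Write a closed vector field as a smooth field plus finitely many closed pieces whose images under suitable smooth conservative maps have a much smaller sum.}
\end{quote}
In Section~\ref{sec:swindle}, the pieces will be displaced slightly and independently of one another, so the estimate must not rely on cancellation between them.

\subsection{Fragmentation into cones}
In this subsection, $\omega$ is the standard volume form or the standard symplectic form on $\R^n$, and $B_\varrho$ is the open ball of radius $\varrho$ about the origin.
Let $G$ be the group of conservative linear maps, that is, $\mathrm{SL}_n(\R)$ or $\mathrm{Sp}_n(\R)$.
For $\delta>0$, let $Z_\delta=\delta\Z^n\cap B_2$, and for $z\in Z_\delta$, let $Q_z=z+[-\delta,\delta]^n$.

\begin{Lem}\label{lem:cones}
There is a constant $C$, depending only on $n$ and $r$, with the following property.
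For every $A\geq1$, there is a family $\{a_i\}_{i\in I}$ in $G$, with $|I|\leq CA^n$, such that for all sufficiently small $\delta$, every closed $C^r$ field $X$ supported in $B_1$ has a decomposition
\[
X=X_0+\sum_{i\in I}\sum_{z\in Z_\delta}X_{i,z}
\]
into closed fields depending linearly on $X$, where
\begin{enumerate}[(i)]
\item $X_0$ is smooth and supported in $B_3$, and $X\mapsto X_0$ is bounded from the $C^0$ norm to every $C^l$ norm,
\item $X_{i,z}$ is supported in $Q_z$, and $X\mapsto X_{i,z}$ is bounded in the $C^s$ norm for every non-integer $s\in(1,r]$, and
\item $\|(a_i)_*X_{i,z}\|_r\leq CA^{r_0-r-n}\|X\|_r$.
\end{enumerate}
The bounds in (i) and (ii) may depend on $A$ and $\delta$.
\end{Lem}

\begin{proof}
The construction involves a positive integer $J$, which is chosen last.
Constants written $C$ are independent of $A$, $\delta$, and $J$.

\smallskip
\emph{Step 1: scalar potentials.}
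Fix a smooth even function $\beta$ supported in $\{1/2\leq|\xi|\leq2\}$ with $\sum_{j\in\Z}\beta(2^{-j}\xi)=1$ for $\xi\neq0$.
Fix a smooth partition of unity $\gamma_1,\dots,\gamma_n$ on $\R^n\smallsetminus\{0\}$ by even functions, homogeneous of degree zero, such that $|\xi_\mu|\geq|\xi|/(2\sqrt n)$ on the support of $\gamma_\mu$.
Set
\[
X^{\mathrm{hi}}=\sum_{j\geq J}\beta(2^{-j}D)X,\qquad
\chi_\mu(\xi)=\frac{\beta(\xi)\gamma_\mu(\xi)}{\sqrt{-1}\,\xi_\mu},\qquad
K_\mu u=\sum_{j\geq J}2^{-j}\chi_\mu(2^{-j}D)u .
\]
In the volume case, let $X^1,\dots,X^n$ be the components of $X$, and for $\mu\neq\nu$ define
\[
\sV_{\mu\nu}S=(\partial_\mu S)\frac{\partial}{\partial x_\nu}-(\partial_\nu S)\frac{\partial}{\partial x_\mu}.
\]
Since $\sum_\nu\xi_\nu\widehat{X^\nu}=0$, comparing Fourier transforms gives $\gamma_\mu(D)X^{\mathrm{hi}}=\sum_{\nu\neq\mu}\sV_{\mu\nu}K_\mu X^\nu$.
In the symplectic case, define $\sV S$ by $\iota_{\sV S}\omega=dS$, and write $\iota_X\omega=\sum Y_\mu\,dx_\mu$.
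Since $\xi_\nu\widehat{Y_\mu}=\xi_\mu\widehat{Y_\nu}$, we have $\gamma_\mu(D)X^{\mathrm{hi}}=\sV K_\mu Y_\mu$.

In both cases, $X^{\mathrm{hi}}$ is a sum of at most $n^2$ terms $\sV S$.
Here $S=K_\mu u$, the function $u$ is a component of $X$ up to sign, and $\sV$ is one of the operators above, each of which produces closed fields.
In Steps 2 and 3 we treat a single term.
After a signed permutation of the coordinates normalizing $G$, we may assume that $\mu=1$, that $\sV=\sV_{1n}$ in the volume case, and that $\omega=\sum_{l\leq n/2}dx_l\wedge dx_{n/2+l}$ in the symplectic case.
We write $\chi=\chi_1$.

\smallskip
\emph{Step 2: the maps $a_i$.}
Let $q=1$ in the volume case and $q=n/2$ in the symplectic case, and write $\xi=(\xi',\xi'')\in\R^{n-q}\times\R^q$.
For $t\in\R^q$, define a linear map $W_t\colon\R^{n-q}\to\R^q$ by
\[
W_t\xi'=t\xi_1\quad\text{(volume)},\qquad
W_t\xi'=(t\cdot\xi',\,t_2\xi_1,\dots,t_q\xi_1)\quad\text{(symplectic)}.
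\]
In the symplectic case, $W_t$ is symmetric.
When $\xi_1\neq0$, the map $t\mapsto W_t\xi'$ is a linear automorphism of $\R^q$.
Hence, the equation $\xi''=W_{t(\xi)}\xi'$ defines a smooth even function $t(\xi)$ on $\{\xi_1\neq0\}$, which we think of as the slope of $\xi$.

Let $N=A^{n/q}$, and for $i\in\Z^q$ set
\[
\Lambda_i\xi=(\xi',\,N\xi''-W_i\xi'),\qquad\text{so that}\qquad t(\Lambda_i\xi)=Nt(\xi)-i .
\]
Let $a_i$ be the inverse transpose of $A^{-1}\Lambda_i$.
The determinant of $A^{-1}\Lambda_i$ is $A^{-n}N^q=1$.
In the symplectic case, $N=A^2$, and
\[
A^{-1}\Lambda_i=\begin{pmatrix}A^{-1}&0\\-A^{-1}W_i&A\end{pmatrix}
\]
is symplectic because $W_i$ is symmetric.
So $a_i\in G$ in both cases.

We claim that, for every function $\phi$,
\begin{equation}\label{eq:push}
(a_i)_*\sV\phi=A^{r_0+1-n}\,\sV(\phi\circ a_i^{-1}).
\end{equation}
In the symplectic case, the factor is $1$, and this is the naturality of Hamiltonian vector fields.
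In the volume case, $a_i$ preserves the $(x_1,x_n)$-plane and its orthogonal complement.
It follows that $(a_i)_*\sV\phi$ is $\sV(\phi\circ a_i^{-1})$ multiplied by the determinant of $a_i$ on that plane, which is $A^2/N=A^{2-n}$.

\smallskip
\emph{Step 3: the cones.}
Fix $\psi\in C_c^\infty(\R^q)$ whose integer translates sum to $1$, and set
\[
\chi^i(\xi)=\chi(\xi)\,\psi(Nt(\xi)-i),\qquad S_{i}^j=2^{-j}\chi^i(2^{-j}D)u,\qquad S_i=\sum_{j\geq J}S_i^j .
\]
These functions are real, by the parity of the symbols, and $S=\sum_iS_i$.
The slope is bounded on $\supp\chi$, so $\chi^i$ is nonzero for at most $CN^q=CA^n$ values of $i$.
We discard the other values.

Fix $\zeta\in C_c^\infty(\R^{n-q}\smallsetminus\{\xi_1=0\})$ such that $\zeta(\xi')=1$ for $\xi\in\supp\chi$, and let $w(\xi)=\zeta(\xi')\psi(t(\xi))$.
Then $w\in C_c^\infty(\R^n)$ is independent of $A$ and $i$, and
\[
\chi^i=(w\circ\Lambda_i)\,\chi .
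\]
This has two consequences.
First, $(w\circ\Lambda_i)(2^{-j}D)$ is convolution with a function of $L^1$ norm $\|\check w\|_{L^1}$, so (L1) gives
\[
\|S_i^j\|_0\leq C2^{-j(r+1)}\|X\|_r .
\]
Second, the Fourier transform of $S_i^j$ is supported in $2^j\Lambda_i^{-1}(\supp w)$.
Therefore, that of $S_i^j\circ a_i^{-1}$ is supported in $2^jA^{-1}\supp w$, which lies in $\{|\xi|\leq CA^{-1}2^j\}$.
In other words, $a_i$ moves the whole cone down the telescope by a factor comparable to $A$.
By (L2) and Bernstein's inequality,
\begin{equation}\label{eq:gain}
[S_i\circ a_i^{-1}]_{r+1}\leq CA^{-r-1}\|X\|_r
\qquad\text{and}\qquad
\|S_i\circ a_i^{-1}\|_{k+1}\leq C2^{-J\alpha}\|X\|_r .
\end{equation}

\smallskip
\emph{Step 4: localization in space.}
Let $I$ be the disjoint union, over the terms in Step 1, of the sets of indices retained in Step 3.
Then $|I|\leq CA^n$, and the family $\{a_i\}$ depends only on $A$.
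Writing $\sV_i$ for the operator attached to $i$, we have $X^{\mathrm{hi}}=\sum_{i\in I}\sV_iS_i$.

Let $\{\rho_z\}_{z\in\delta\Z^n}$ be a smooth partition of unity with $\rho_z$ supported in $z+[-\delta,\delta]^n$, and let $\rho=\sum_{z\in Z_\delta}\rho_z$.
For small $\delta$, the function $\rho$ is supported in $B_3$ and equals $1$ on $B_{3/2}$.
Define
\[
X_{i,z}=\sV_i(\rho_zS_i),\qquad X_0=X-\sum_{i,z}X_{i,z}=(X-X^{\mathrm{hi}})+\sum_i\sV_i\big((1-\rho)S_i\big).
\]
These fields are closed and have the required supports.
The field $X-X^{\mathrm{hi}}$ is the convolution of $X$ with a Schwartz function.
Each $S_i$ is the convolution of a function supported in $B_1$ with the kernel $\sum_{j\geq J}2^{j(n-1)}\check{\chi}^i(2^jx)$, and this series converges uniformly on $\{|x|\geq1/2\}$ together with all of its derivatives.
As $1-\rho$ vanishes on $B_{3/2}$, this proves (i).
By (L1) and (L2), the map $X\mapsto S_i$ is bounded from $C^s$ to $C^{s+1}$, which proves (ii).

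Finally, since $0\leq\rho_z\leq1$, the Leibniz rule gives
\[
\|(\rho_zS_i)\circ a_i^{-1}\|_{r+1}\leq[S_i\circ a_i^{-1}]_{r+1}+C_{A,\delta}\|S_i\circ a_i^{-1}\|_{k+1},
\]
where $C_{A,\delta}$ is independent of $J$.
Choose $J$ so that $C_{A,\delta}2^{-J\alpha}\leq A^{-r-1}$.
By \eqref{eq:gain}, the right-hand side is then at most $CA^{-r-1}\|X\|_r$, and (iii) follows from \eqref{eq:push}.
\end{proof}

The number of cubes $Q_z$ is enormous, but it does not enter the final estimate, because their images can be placed with bounded overlap.

\begin{Lem}\label{lem:packing}
Let $a\in G$.
For all sufficiently small $\delta$, there are smooth diffeomorphisms $\{b_z\}_{z\in Z_\delta}$, each generated by time-dependent exact fields with primitives supported in $B_5$, such that
\begin{enumerate}[(i)]
\item near $Q_z$, the map $b_z$ is $a$ followed by a translation, and
\item the sets $b_z(Q_z)$ lie in $B_4$, and no point belongs to more than $3^n$ of them.
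\end{enumerate}
\end{Lem}

\begin{proof}
The lattices $\delta\Z^n$ and $a(\delta\Z^n)$ have the same covolume, and $B_3$ has larger volume than $B_2$.
So, for small $\delta$, there is an injection $z\mapsto y_z$ from $Z_\delta$ to $a(\delta\Z^n)\cap B_3$.
No point belongs to more than $3^n$ of the sets $y_z+a([-\delta,\delta]^n)$.

As $G$ is connected, there is a smooth path $a_\tau$ in $G$ from the identity to $a$, which we fix independently of $\delta$.
For small $\delta$, the affine isotopy
\[
x\mapsto a_\tau(x-z)+(1-\tau)z+\tau y_z
\]
keeps a neighborhood of $Q_z$ inside $B_4$.
It is generated by closed, and hence exact, fields on $\R^n$.
Multiply their primitives by a smooth function that equals $1$ on $B_4$ and is supported in $B_5$, and let $b_z$ be the time-one map of the resulting fields.
\end{proof}

\subsection{Vector fields on a closed manifold}
We return to $M$ and combine the two lemmas.

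\begin{Prop}\label{prop:linear}
For every $\theta>0$, there exist $b_1,\dots,b_m\in\cH^\infty$, linear maps $T_0,\dots,T_m\colon\cZ^r\to\cZ^r$ whose sum is the identity, and $\kappa>0$ such that
\begin{enumerate}[(i)]
\item each $T_l$ is bounded in the $C^s$ norm for every non-integer $s\in(1,r]$,
\item $T_0$ takes values in smooth fields and is bounded from $C^r$ to $C^j$ for every $j$, and
\item if $\vp_1,\dots,\vp_m\colon M\to M$ satisfy $\|\vp_l-\id\|_r\leq\kappa$, then
\[
\Big\|\sum_{l=1}^m\big((b_l)_*T_lX\big)\circ\vp_l\Big\|_r\leq\theta\|X\|_r\quad\text{for all }X\in\cZ^r .
\]
\end{enumerate}
\end{Prop}

\begin{proof}
Choose finitely many charts $U_v$, each identified with a neighborhood of $\overline{B_5}$, in which $\omega$ is a constant multiple of the standard form and such that the balls $B_1$ cover $M$.
Let $\{\lambda_v\}$ be a smooth partition of unity subordinate to these balls.
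Given $X\in\cZ^r$, define the closed field $X^v$ by
\[
\iota_{X^v}\omega=d(\lambda_v\,d^*\cG\iota_X\omega).
\]
By (H5), the map $X\mapsto X^v$ is bounded in each of the norms in (i), and $X-\sum_vX^v$ corresponds to the harmonic part of $\iota_X\omega$.

Let $A\geq1$, and take $\delta$ small enough for Lemma~\ref{lem:cones} and for Lemma~\ref{lem:packing} applied to each $a_i$.
Decompose each $X^v$ in its chart by Lemma~\ref{lem:cones}, and enumerate the triples $(v,i,z)$ by $l=1,\dots,m$.
Let $T_lX=X^v_{i,z}$.
Let $b_l$ be the map $b_z$ given by Lemma~\ref{lem:packing} for $a_i$ in the chart $U_v$, extended by the identity; it lies in $\cH^\infty$.
The remainder $T_0X$ is the sum of the harmonic part of $X$ and the fields $X^v_0$.
Properties (i) and (ii) follow.

For (iii), fix $v$ and $i$, and let $l$ range over the triples $(v,i,z)$.
No point lies in more than $3^n$ of the compact sets $b_l(Q_z)$, and the same is true of sufficiently small neighborhoods of these sets.
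So, if $\kappa$ is small, no point lies in the supports of more than $3^n$ of the functions $((b_l)_*T_lX)\circ\vp_l$.
In the chart, $(b_l)_*T_lX$ is a translate of $(a_i)_*X^v_{i,z}$ supported in $B_4$.
By (H2), (H4), and Lemma~\ref{lem:cones}(iii), the sum over $z$ has $C^r$ norm at most $CA^{r_0-r-n}\|X\|_r$, where $C$ is independent of $A$ and $\delta$.
There are at most $CA^n$ pairs $(v,i)$, so the full sum has norm at most $C^2A^{r_0-r}\|X\|_r$.
As $r>r_0$, it suffices to take $A$ large.
\end{proof}

\section{Fragmentation and the swindle}\label{sec:swindle}

We now pass from vector fields to diffeomorphisms.
Composition is not differentiable in the $C^r$ norm, so a product of maps near the identity is not approximated by the sum of their displacements.
It is, however, exactly the sum of their displacements evaluated at slightly different points, and Proposition~\ref{prop:linear}(iii) was designed for this.

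\begin{Prop}\label{prop:reduction}
For every $\eta>0$, there exist $b_1,\dots,b_m\in\cH^\infty$, $\ve_1>0$, and a map $\Psi\colon\cU^r(\ve_1)\to\cD^r$, continuous for the $C^0$ topologies, such that every $f\in\cU^r(\ve_1)$ satisfies
\begin{enumerate}[(i)]
\item $\|\Psi(f)-\id\|_r\leq\eta\|f-\id\|_r$, and
\item $\Psi(f)=cfF^{-1}$, where $F\in\cD^\infty$ and $c$ is a product of $2m$ conjugates in $\cD^r$ of the $b_l^{\pm1}$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $E$, $L$, and $C$ be as in Corollary~\ref{cor:chart}, and apply Proposition~\ref{prop:linear} with $\theta=\eta/(2C)$.
Let $f\in\cD^r$ with $\ve=\|f-\id\|_r$ small.
Below, $O(\ve^j)$ denotes a function whose $C^r$ norm is at most a constant times $\ve^j$.
The constant may depend on the data from Proposition~\ref{prop:linear}, but not on $f$.

Set $X=L(f)$ and $X_l=T_lX$, so that $\|X\|_r\leq C\ve$ and $X_l=O(\ve)$.
Let $F_0\in\cD^\infty$ be the time-one map of the smooth closed field $X_0$, and for $1\leq l\leq m$ let
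\[
F_l=E(X_0+\dots+X_l),\qquad f_l=F_lF_{l-1}^{-1},\qquad g_l=b_lf_lb_l^{-1}.
\]
Since $F_m=E(L(f))=f$, we have the fragmentation $f=f_m\cdots f_1F_0$.
Define
\[
\Psi(f)=g_m\cdots g_1 .
\]
Deleting the $2m$ letters $b_l^{\pm1}$ from this word leaves $fF_0^{-1}$.
Moving these letters to the left instead replaces each by a conjugate, which proves (ii) with $F=F_0$.

We next check continuity.
The maps $E$ and $L$ are $C^0$-continuous.
By (H1) and Proposition~\ref{prop:linear}(i), each $T_l$ is continuous from the $C^0$ topology on a ball of $\cZ^r$ to the $C^1$ topology.
The time-one map depends continuously on a $C^1$ field, and composition and inversion of homeomorphisms of $M$ are continuous.
Hence, $\Psi$ is $C^0$-continuous.

It remains to prove (i).
For $0\leq j\leq m$, we have
\[
F_j=\id+X_0+\dots+X_j+O(\ve^2).
\]
For $j\geq1$, this is Corollary~\ref{cor:chart}.
For $j=0$, it holds because $\|X_0\|_{k+2}$ is at most a constant times $\ve$, by Proposition~\ref{prop:linear}(ii).
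Extend $b_l$ to a smooth map of $\R^D$ and apply (H3) to the remainder in its first-order Taylor formula.
Composing on the right with $b_l^{-1}$, we obtain
\[
b_lF_jb_l^{-1}=\id+(b_l)_*(X_0+\dots+X_j)+O(\ve^2).
\]
Let $\psi_l=b_lF_{l-1}^{-1}b_l^{-1}$, so that $\psi_l=\id+O(\ve)$ by (H2).
Then, again using (H2),
\[
g_l-\id=\big(b_lF_lb_l^{-1}-b_lF_{l-1}b_l^{-1}\big)\circ\psi_l=\big((b_l)_*X_l\big)\circ\psi_l+O(\ve^2).
\]
In particular, $g_l=\id+O(\ve)$, and so $\vp_l=\psi_lg_{l-1}\cdots g_1$ is also $\id+O(\ve)$.
Summing,
\[
\Psi(f)-\id=\sum_{l=1}^m(g_l-\id)\circ g_{l-1}\cdots g_1=\sum_{l=1}^m\big((b_l)_*X_l\big)\circ\vp_l+O(\ve^2).
\]
Choose $\ve_1$ so small that, whenever $\ve\leq\ve_1$, all of the maps above are defined, $\|\vp_l-\id\|_r\leq\kappa$ for each $l$, and the last error term has norm at most $\eta\ve/2$.
By Proposition~\ref{prop:linear}(iii), the main term has norm at most $\theta C\ve=\eta\ve/2$, and (i) follows.
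\end{proof}

The role of \eqref{eq:swindle} is now played by the equation $h=\Psi(hf)$.
As in Mather's work, a fixed point theorem takes the place of the infinite product.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Corollary~\ref{cor:chart} and (H2), there exist $C_0\geq1$ and $0<\ve_2\leq\min\{\ve_0,\ve_0'\}$ such that
\[
\|L(f)\|_r\leq C_0\ve\quad\text{and}\quad\|E(Y)f-\id\|_r\leq C_0\ve
\]
whenever $\ve\leq\ve_2$, $f\in\cU^r(\ve)$, and $Y\in\cZ^r(\ve)$.
Apply Proposition~\ref{prop:reduction} with $\eta=C_0^{-2}$, and set $\ve=\min\{\ve_2,\ve_1/C_0\}$.
We show that $\cU^r(\ve)$ is the desired neighborhood.

Fix $f\in\cU^r(\ve)$.
If $Y\in\cZ^r(\ve)$, then $E(Y)f\in\cU^r(C_0\ve)$, and so $\Psi(E(Y)f)\in\cU^r(\ve/C_0)$.
Therefore,
\[
Y\mapsto L\big(\Psi(E(Y)f)\big)
\]
is a $C^0$-continuous map of $\cZ^r(\ve)$ to itself.
A uniform limit of closed forms is closed, so by (H1), $\cZ^r(\ve)$ is a compact convex subset of the Banach space of continuous vector fields.
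By Schauder's theorem, the map has a fixed point $Y$.

Let $h=E(Y)\in\cD^r$.
As $E\circ L$ is the identity, $h=\Psi(hf)$.
Proposition~\ref{prop:reduction}(ii) gives $h=chfF^{-1}$, that is,
\[
f=(h^{-1}c^{-1}h)\,F .
\]
Here $F\in\cD^\infty$, and $h^{-1}c^{-1}h$ is a product of $2m$ conjugates of the $b_l^{\pm1}$.
\end{proof}

\section{Normal generators and simplicity}

To finish, we show that the smooth exact diffeomorphisms normally generate $\cH^r$, and that no nontrivial normal subgroup can avoid them.

\begin{Prop}\label{prop:closure}
The normal closure of $\cH^\infty$ in $\cD^r$ is $\cH^r$, and $\cD^r=\cH^r\cD^\infty$.
\end{Prop}

\begin{proof}
Let $\mathcal N$ be this normal closure.
It is contained in $\cH^r$, as $\cH^r$ is normal in $\cD^r$.
By Theorem~\ref{thm:local}, the subgroup $\mathcal N\cD^\infty$ contains $\cU^r(\ve)$ for some $\ve>0$, so it is all of $\cD^r$ by Proposition~\ref{prop:generation}(1).
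Given $f\in\cH^r$, write $f=cF$ with $c\in\mathcal N$ and $F\in\cD^\infty$.
Then $F\in\cH^r\cap\cD^\infty=\cH^\infty$ by Proposition~\ref{prop:generation}(2), and hence $f\in\mathcal N$.
\end{proof}

\begin{Prop}\label{prop:minimal}
Every nontrivial subgroup of $\cD^r$ that is normalized by $\cH^r$ contains $\cH^r$.
\end{Prop}

\begin{proof}
Let $K$ be such a subgroup.
Choose $g\in K$ and an open ball $U$ with $g(U)\cap U=\varnothing$, and choose non-commuting $a,b\in\cH^\infty$ supported in $U$.
The commutator $[a,g]=a\,(ga^{-1}g^{-1})$ lies in $K$.
Its second factor is supported in $g(U)$, so it commutes with $a$ and $b$.
It follows that $[a,b]=[[a,g],b]\in K$.
Thus $K\cap\cH^\infty$ is a nontrivial normal subgroup of $\cH^\infty$, and Theorem~\ref{thm:smooth} gives $\cH^\infty\subset K$.

Since $\cH^r$ is normal in $\cD^r$, this argument applies to every conjugate of $K$ in $\cD^r$.
Hence, $K$ contains every conjugate of $\cH^\infty$, and so it contains $\cH^r$ by Proposition~\ref{prop:closure}.
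\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:volume} and~\ref{thm:symplectic} and Corollary~\ref{cor:quotient}]
Applying Proposition~\ref{prop:minimal} to normal subgroups of $\cH^r$ proves both theorems.
Applying it to normal subgroups of $\cD^r$ proves part (1) of the corollary.
The homomorphism in part (2) is injective by Proposition~\ref{prop:generation}(2) and surjective by Proposition~\ref{prop:closure}.
Finally, $\cH^r$ is simple and non-abelian, so $\cH^r=[\cH^r,\cH^r]\subset[\cD_0^r,\cD_0^r]\subset\cH^r$, which is part (3).
\end{proof}

\end{document}
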